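\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,parskip}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\calP}{\mathcal{P}}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\scl}{scale}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\img}{img}
\DeclareMathOperator{\br}{br}
\DeclareMathOperator{\load}{load}
\DeclareMathOperator{\up}{up}
\DeclareMathOperator{\port}{port}

\title{Tree Embeddings with Copies for\\ Network Design Against Vertex Failures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Survivable network design asks for a cheap subgraph with up to $k$ disjoint paths between each of several terminal pairs. When the paths must be vertex-disjoint, known algorithms lose a factor polynomial in $k$. Such a loss is unavoidable if every requirement is to be met exactly.

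\smallskip

We show that the dependence on $k$ disappears if an arbitrarily small fraction of each requirement may be dropped. Our tool is a tree embedding with $O(\log^2 n)$ copies of each vertex that tolerates vertex failures. Whichever $f$ vertices fail, every surviving path lifts to a chain of tree paths that meet only at $O(f\log^3 n)$ special vertices.

\smallskip

From this embedding we obtain a randomized poly-time \emph{online} algorithm that provides a $(1-\epsilon)$ fraction of every vertex-connectivity requirement at $\mathrm{poly}(\log n)/\epsilon$ times the optimal cost of meeting the requirements in full. To our knowledge, no poly-log guarantee was known for any constant fraction, even offline. The algorithm also handles requirements between sets of vertices.
\end{abstract}

\section{Introduction}

The survivable network design problem (SNDP) asks for a minimum-cost subgraph in which each given pair of terminals is joined by a required number of disjoint paths. Let $k$ be the largest requirement. For edge-disjoint paths the offline problem has a $2$-approximation regardless of $k$ \cite{Jain}. For vertex-disjoint paths the best published ratio is the $O(k^3\log n)$ of Chuzhoy and Khanna \cite{CK}. Under standard complexity assumptions, this version is hard to approximate within $k^{\Omega(1)}$ \cite{CCK} and within $2^{\log^{1-\delta}n}$ for every $\delta>0$ \cite{KKL}.

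The dependence on $k$ is also the central issue online, where requirements arrive one at a time and purchases are final. Gupta, Krishnaswamy and Ravi \cite{GKR12} gave an $\tilde O(k\log^3 n)$-competitive algorithm for edge connectivity. Whether the factor $k$ can be made logarithmic has been asked repeatedly since; see \cite{DEHLS}. For edge connectivity the answer is known to be yes when the algorithm may fall short of the requirements. Dehghani et al.\ \cite{DEHLS} give up a constant factor in connectivity, and Hajiaghayi and Seddighin \cite{HS} recently made this loss arbitrarily small.

For vertex connectivity, the hardness results leave only this relaxed form of the question open to efficient algorithms: can one provide most of the connectivity at poly-log times the optimal cost? The one result we know in this direction is due to Naor, Panigrahi and Singh \cite{NPS}. It requires all pairs to share a source, gives up about half of the connectivity, and still pays a factor of $k$.

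There is a simple reason that the tools for edges do not carry over. The algorithm of \cite{GKR12} is built around a low-stretch spanning tree. Deleting $f$ edges from a tree leaves $f+1$ pieces, so a random sample of the other edges can reconnect the pieces for every choice of deletions. Deleting one vertex can leave $n-1$ pieces, and many graphs have no spanning tree of low degree. An adversary who sees the tree simply removes a vertex on which it relies.

Haeupler, Hershkowitz and Zuzic \cite{HHZ} faced a different adversary who sees the tree, one who then chooses badly stretched requests. Their \emph{copy tree embeddings} merge several trees, so that each vertex has a few copies and every subgraph lifts to the result with its connectivity intact. Connectivity problems on the graph then become group Steiner problems on the tree. We use the same idea against the adversary who chooses the failures.

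\subsection{Our Contributions}

We answer the question above affirmatively. We first describe the embedding. In it, each tree node records both the graph edges that pay for it and the graph edges that it buys.

\begin{definition}[Copy Forest]
A copy forest for an unweighted graph $G=(V,E)$ is a rooted forest with a vertex $z(J)\in V$ for each tree $J$ and two sets $\supp(\nu),\img(\nu)\subseteq E$ for each non-root node $\nu$. The \emph{branch} $\br(\lambda)$ of a node $\lambda$ is the set of non-root nodes on the path from the root to $\lambda$.
\begin{enumerate}
\item A path $Q$ of $G$ \emph{supports} $\lambda$ if $Q$ has an edge in $\supp(\nu)$ for every $\nu\in\br(\lambda)$.
\item A node $\lambda$ of the tree $J$ \emph{reaches} $w\in V$ in $G-F$ if $\bigcup_{\nu\in\br(\lambda)}\img(\nu)$ contains a (possibly trivial) path from $z(J)$ to $w$ with no vertex in $F$.
\item The \emph{load} of an edge is $\load(e):=\sum_{\nu:\,e\in\supp(\nu)}|\img(\nu)|$.
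\end{enumerate}
\end{definition}

In the language of \cite{HHZ}, a subgraph maps forward to the nodes whose supports it meets, and a set of nodes maps back to the union of its images.

\begin{definition}[Fault-Tolerant Copy Tree Embedding]\label{def:emb}
A random copy forest is an $\alpha$-approximate fault-tolerant copy tree embedding with portal number $\beta$ if it has the following properties.
\begin{enumerate}
\item \textbf{Connectivity Preservation:} In every outcome, each $F\subseteq V$ has a set $Z(F)\subseteq V\setminus F$ of at most $\beta|F|$ \emph{portals} such that the following holds. For every path $Q$ in $G-F$ there is a sequence $w_0,\ldots,w_{q+1}$, where $w_0$ and $w_{q+1}$ are the first and last vertices of $Q$ and the other terms are portals. For each $0\le s\le q$, some tree has two nodes that are supported by $Q$ and reach $w_s$ and $w_{s+1}$, respectively, in $G-F$.
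\item \textbf{Cost Preservation:} $\E[\load(e)]\le\alpha$ for every edge $e$.
\end{enumerate}
\end{definition}

The forest is chosen before $F$, and the portals appear only in the analysis. Unlike \cite{HHZ}, we preserve cost only in expectation. Our copies serve to make the first property hold for all failure sets at once.

\textbf{Construction (Section~\ref{sec:constr}).} We assign levels to the vertices so that vertices of equal level are joined by short paths in a subgraph of low degree. We then cluster the graph at every level and every distance scale, and give each cluster its own tree. Below, $n$ bounds the number of vertices and edges and $\ell:=\lceil\log_2 n\rceil+1$.

\begin{theorem}\label{thm:emb}
For any unweighted graph one can sample in poly-time an $O(\ell^7)$-approximate fault-tolerant copy tree embedding with portal number $7\ell^3$. It has at most $\ell^2n$ trees and $O(\ell^3n)$ nodes, and every branch has at most $\ell$ nodes.
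\end{theorem}

\textbf{Rounding (Section~\ref{sec:round}).} Group Steiner rounding on this forest turns any fractional solution into a subgraph that is larger by only a poly-log factor. If $f+1$ units of fractional flow survive the failure of $f$ vertices, then a path of the subgraph survives too. The number of portals and the surviving flow both grow linearly in $f$, and this is why $k$ cancels.

\textbf{Application 1: Survivable Network Design (Section~\ref{sec:sndp}).} We work with a general kind of request. A request $(S,T,r,b)$ consists of disjoint sets $S,T\subseteq V$, an integer $r\ge1$ and capacities $b:V\to\{1,2,\ldots,\infty\}$. It asks for $r$ edge-disjoint $S$--$T$ paths such that each vertex $v$ lies on at most $b(v)$ of them. Vertex connectivity between $u$ and $v$ is the case $S=\{u\}$, $T=\{v\}$ with $b=1$ on all other vertices and $b(u)=b(v)=\infty$. Edge and element connectivity are special cases too.

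Edges have nonnegative costs, and $\OPT$ is the least cost of a subgraph meeting all requests in full. Here $n$ is a known upper bound on the numbers of vertices, edges and requests.

\begin{theorem}\label{thm:main}
For every $\epsilon\in(0,1)$ there is a randomized poly-time online algorithm that always provides $\lceil(1-\epsilon)r\rceil$ of the $r$ paths of each request. Its expected cost against an oblivious adversary is $O(\epsilon^{-1}\log^{15}n)\cdot\OPT$. Offline, the factor improves to $O(\epsilon^{-1}\log^{12}n)$.
\end{theorem}

Some relaxation is necessary, and the dependence on $1/\epsilon$ cannot be poly-logarithmic. Indeed, for $\epsilon<1/k$ the requirements are met exactly, so the hardness of \cite{KKL} applies. We have not tried to optimize the powers of $\log n$.

\textbf{Application 2: Thinning a Graph (Section~\ref{sec:sndp}).} At the other end of the tradeoff, cost and connectivity can be scaled down together. Let $\kappa_G(u,v)$ be the maximum number of internally disjoint $u$--$v$ paths in $G$.

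\begin{theorem}\label{thm:thin}
For every $\gamma\ge1$, every graph $G$ with nonnegative edge costs has a subgraph $H$ with at most a $1/\gamma$ fraction of the total cost such that $\kappa_H(u,v)\ge\lfloor\kappa_G(u,v)/O(\gamma\log^{12}n)\rfloor$ for all pairs $u\ne v$.
\end{theorem}

\section{Additional Related Work}

\subsection{Survivable Network Design}

Better offline ratios are known for vertex connectivity with a single source \cite{Nutov}, though they remain at least linear in $k$. Recent online work treats augmentation problems, for edge connectivity \cite{GHL} and for vertex connectivity \cite{LMT}.

For \emph{edge} connectivity between sets, Chalermsook, Grandoni and Laekhanukit \cite{CGL} obtain an $\Omega(1/\log n)$ fraction of each requirement at poly-log cost. Chen, Laekhanukit, Liao and Zhang \cite{CLLZ} meet the requirements exactly and lose $\mathrm{poly}(k,\log n)$. Both algorithms are offline. Theorem~\ref{thm:main} raises the fraction in \cite{CGL} to $1-\epsilon$, allows vertex failures, and works online.

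Our rounding combines known ingredients: the tree rounding of Garg, Konjevod and Ravi \cite{GKR00}, its two-sided use for set connectivity \cite{CEGS,NPS}, and a count of the cuts among the few pieces left by a failure, as in \cite{GKR12}. Our fractional algorithm is the doubling scheme of Alon et al.\ \cite{AAABN}.

\subsection{Tree Embeddings and Low-Degree Hierarchies}

Embeddings in which a point has several images go back to Bartal and Mendel \cite{BM}; see also the clan embeddings of Filtser and Le \cite{FL}. These, like \cite{HHZ}, do not consider failures.

Duan and Pettie \cite{DP} introduced hierarchies of low-degree trees for connectivity oracles under vertex failures. The closest work to our construction is that of Long \cite{Long}, who extends these hierarchies to distances using length-constrained expanders. He also splits a surviving path into segments that lie in clusters without failures. Our Lemma~\ref{lem:backbone} is a statement of the same kind as his hierarchy, which we prove directly by ball growing in the style of Awerbuch and Peleg \cite{AP}. The new difficulty in network design is that we must pay for every tree edge used. Lemma~\ref{lem:lift} arranges for the lifted path itself to pay for them, in a way that does not depend on the failures.

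\section{Graph Notation and Assumptions}

All graphs are undirected. In Sections~\ref{sec:constr} and~\ref{sec:round}, $G=(V,E)$ is simple and unweighted with at most $n\ge2$ vertices and at most $n$ edges. Costs return in Section~\ref{sec:sndp}. We write $d_G$ for distance in $G$, $G-F$ for $G$ with the vertices of $F$ deleted, and $|H|$ for the number of edges of $H$. Paths are simple. For $x\in\mathbb{R}_{\ge0}^E$ we write $x(K):=\sum_{e\in K}x_e$ and $|x|:=x(E)$.

We use the standard low-diameter decomposition.

\begin{lemma}[\cite{Bartal,MPX}]\label{lem:ldd}
Given an unweighted graph on at most $n$ vertices and $1\le D\le n$, one can sample in poly-time a partition of its vertices into clusters that induce connected subgraphs of diameter less than $D$. The endpoints of each edge are separated with probability $O(\log n)/D$.
\end{lemma}

\section{Fault-Tolerant Copy Tree Embedding Construction}\label{sec:constr}

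In this section we prove Theorem~\ref{thm:emb}. We first build a low-degree subgraph, the backbone, which will keep the number of portals small. We then build nested decompositions and turn them into a copy forest. Finally we show how to lift a path around a failure set.

\subsection{A Low-Degree Backbone}

Given a level function $\lev$ on $V$, let $G_i$ be the subgraph induced by the vertices of level at most $i$.

\begin{lemma}\label{lem:backbone}
One can compute in poly-time a function $\lev:V\to\{0,\ldots,\ell-1\}$ and a subgraph $B$ of maximum degree at most $6\ell^3$ such that $d_B(a,a')\le8\ell\cdot d_{G_i}(a,a')$ whenever $\lev(a)=\lev(a')=i$.
\end{lemma}

We obtain this by repeatedly applying the next lemma.

\begin{lemma}\label{lem:onelevel}
Given terminals $U\subseteq V$, one can compute in poly-time a set $X\subseteq V$ with $|X|\le|U|/2$ and a subgraph $B_U$ of maximum degree at most $6\ell^2$ such that $d_{B_U}(a,a')\le8\ell\cdot d_{G-X}(a,a')$ for all $a,a'\in U\setminus X$.
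\end{lemma}

\begin{proof}
Every vertex has a counter, initially zero and never reset. At all times $X$ is the set of vertices whose counter has reached $4\ell^2$. We grow a collection of trees and let $B_U$ be the union of those that are \emph{completed}.

\emph{The procedure.} For each $R\in\{2^0,\ldots,2^{\ell-1}\}$, declare all terminals unfinished, and run passes until every terminal is finished or in $X$. A pass starts with $Y=\emptyset$ and makes the unfinished terminals outside $X$ \emph{active}.

To \emph{extend} a tree $M$ by a set $A\subseteq U$, fix the set $V_0$ of its current vertices and repeat the following while possible. Pick $a\in A$ outside $M$ that has a path of length at most $R$ to $V_0$ in $G-X-Y$. Take a shortest such path, and let $y$ be its first vertex in $M$. Add the segment from $a$ to $y$ to $M$, and increment the counter of $y$.

While active terminals remain, the pass lets $M^0$ consist of one of them and performs rounds. A round extends $M^0$ by $U$ to get $M^1$, and then extends $M^1$ by the active terminals to get $M^2$. If $M^2$ has more than twice as many active terminals as $M^0$, a new round starts with $M^2$ in the role of $M^0$. Otherwise we complete $M^1$ and add its vertices to $Y$. We then finish the active terminals of $M^0$ and deactivate all active terminals of $M^2$.

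\emph{Radius.} During an extension, every vertex $v\notin X$ of $M$ satisfies $d_M(v,V_0)\le d_{G-X-Y}(v,V_0)$. Indeed, the right side never decreases. The inequality for $y$ implies it for the new segment, because that segment begins a shortest path through $y$. Hence each added vertex is within distance $R$ of $V_0$ in $M$. A tree has at most $\ell$ rounds, so its radius is at most $2\ell R$.

\emph{Size of $X$ and degrees.} A pass finishes at least half of its active terminals, so there are at most $\ell$ passes for each $R$ and at most $\ell^2$ overall. Each increment adds a terminal $a$ to a tree. Either $a$ ends up in the completed tree and enters $Y$, or $a$ was added in the last extension and is deactivated. Each of these happens to $a$ at most once per pass. So there are at most $2\ell^2|U|$ increments in total, and $|X|\le|U|/2$.

The degree of a vertex in a completed tree is at most $2$ plus the number of increments it received while that tree grew. Completed trees of one pass are vertex-disjoint, and no counter exceeds $4\ell^2$. The degree in $B_U$ is therefore at most $2\ell^2+4\ell^2$.

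\emph{Stretch.} We claim that whenever a tree is started, each active terminal is outside $X$ and has no path of length at most $R$ to $Y$ in $G-X$. Only vertices of the current tree enter $X$, and its active terminals are then deactivated. Next, suppose a terminal stays active after $M^1$ is completed and has such a path to $M^1$. By induction the path avoids the old set $Y$, so the last extension would have added the terminal to $M^2$. This is a contradiction, and the claim follows.

Now let $a\ne a'$ be terminals outside the final set $X$, joined in $G-X$ by a path of length $d$. Choose $R$ with $d\le R<2d$, and consider the round that finishes $a$ for this $R$. By the claim, the path avoids $Y$. Since $a$ is in $M^0$, the extension by $U$ puts $a'$ in $M^1$. Thus $d_{B_U}(a,a')\le4\ell R\le8\ell d$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:backbone}]
Let $U_0:=V$, and let $U_{i+1}$ be the set $X$ that Lemma~\ref{lem:onelevel} returns for $U_i$. Then $U_\ell=\emptyset$. Set $\lev(v):=\max\{i:v\in U_i\}$ and $B:=\bigcup_{i<\ell}B_{U_i}$. Vertices of level $i$ lie in $U_i\setminus U_{i+1}$, and $G_i$ is a subgraph of $G-U_{i+1}$. The distance bound follows.
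\end{proof}

\subsection{From Levels to Nested Decompositions}

Let $h:=\ell-1$. For each level $i$ and \emph{scale} $j$ in $\{0,\ldots,h\}$ we define a partition $\calP_{i,j}$ of the vertices of $G_i$. The clusters of $\calP_{i,h}$ are the components of $G_i$. The other partitions are defined in decreasing order of $i$ and $j$. To obtain $\calP_{i,j}$, keep those edges of $G_i$ whose endpoints share a cluster in $\calP_{i,j+1}$ and, if $i<h$, also in $\calP_{i+1,j}$. Then apply Lemma~\ref{lem:ldd} with $D=2^j$.

Let $C_{i,j}(v)$ be the cluster of $\calP_{i,j}$ containing $v$, for $i\ge\lev(v)$. We regard a cluster as labeled by its pair $(i,j)$. Each cluster of scale $j$ induces a connected subgraph of diameter less than $2^j$, so $C_{i,0}(v)=\{v\}$. The partitions are nested in both indices:
\begin{equation}\label{eq:nest}
C_{i,j}(v)\subseteq C_{i',j'}(v)\qquad\text{whenever } i\le i' \text{ and } j\le j'.
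\end{equation}
The level of an edge or path is the largest level of its vertices. The scale $\scl(e)\ge1$ of an edge $e$ is the least $j$ for which its endpoints share a cluster of $\calP_{\lev(e),j}$. The scale of a path is the largest scale of its edges, or $0$ if it has none. By \eqref{eq:nest}, a path $I$ lies in a single cluster of $\calP_{\lev(I),\scl(I)}$, which we call $C(I)$. If $I'$ is a subpath of $I$, then $C(I')\subseteq C(I)$.

\begin{lemma}\label{lem:scale}
Every edge $e$ satisfies $\E[2^{\scl(e)}]=O(\ell^3)$.
\end{lemma}
\begin{proof}
Suppose $\scl(e)>j$. Take a coordinatewise maximal pair $(i',j')\ge(\lev(e),j)$ at which the endpoints of $e$ are separated. Then $j'<h$, and $e$ was kept and then cut when $\calP_{i',j'}$ was formed. For a fixed pair this has probability $O(\ell)/2^{j'}$. Summing over pairs gives $\Pr[\scl(e)>j]=O(\ell^2)/2^j$. Multiplying by $2^{j+1}$ and summing over $j<h$ proves the lemma.
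\end{proof}

\subsection{From Nested Decompositions to Copy Trees}

Let the \emph{center} $z(C)$ of a cluster be a fixed vertex of largest level in $C$. Consider $C\in\calP_{i,j}$ with $j<h$, and let $C^+\in\calP_{i,j+1}$ contain it. We fix up to two paths from $z(C)$ to $z(C^+)$.
\begin{enumerate}
\item The \emph{inner path} of $C$ is a shortest such path inside $C^+$.
\item If $z(C)$ has level $i$, then so does $z(C^+)$, and the \emph{backbone path} of $C$ is a shortest such path in $B$.
\end{enumerate}
Let $\up(C)$ be the set of edges on these paths. By Lemma~\ref{lem:backbone}, $|\up(C)|\le(8\ell+1)2^{j+1}\le18\ell\cdot2^j$.

\textbf{The forest.} Every cluster $J\in\calP_{i,j}$, for every $i$ and $j$, is the root of its own tree. We also call this tree $J$, and its vertex is the center $z(J)$. The tree has a node for each cluster $C\subseteq J$ of $\calP_{i,j'}$ with $j'<j$, and the parent of $C$ is $C^+$. The scale-$0$ node $\{u\}$ is the copy of $u$ in this tree; it is the root when $j=0$. It has one child $(u,e)$ for each edge $e$ of $G$ incident to $u$.

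For a non-root node $C=C_{i,j'}(u)$ we set
\[
\supp(C):=\{e: e\text{ has an endpoint in }C\text{ and }\scl(e)>j'\},\qquad
\img(C):=\bigcup_{i'\ge i}\up(C_{i',j'}(u)).
\]
By \eqref{eq:nest}, the image does not depend on the choice of $u\in C$. For a leaf we set
\[
\supp(u,e):=\{e\},\qquad
\img(u,e):=\{e\}\cup\bigcup_{v\in e}\ \bigcup_{i'\ge\lev(v)}\ \bigcup_{j'<\scl(e)}\up(C_{i',j'}(v)).
\]
A vertex lies in at most $\ell^2$ clusters and so has at most $\ell^2$ copies. The bounds on the trees, nodes and branches in Theorem~\ref{thm:emb} follow.

\begin{lemma}\label{lem:load}
Every edge $e$ satisfies $\E[\load(e)]=O(\ell^7)$.
\end{lemma}
\begin{proof}
Each node whose support contains $e$ lies on the branch of a leaf $(u,e)$, and there are at most $2\ell^2$ such leaves. On one such branch, these nodes are the leaf and at most one cluster for each scale $j'<\scl(e)$. The image of the leaf has $O(\ell^22^{\scl(e)})$ edges, and that of the cluster has $O(\ell^22^{j'})$. Hence $\load(e)=O(\ell^42^{\scl(e)})$, and Lemma~\ref{lem:scale} applies.
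\end{proof}

\subsection{Lifting Paths Around Failures}

Fix any outcome of the construction and any $F\subseteq V$. A cluster is \emph{dirty} if it contains a vertex of $F$ and \emph{clean} otherwise. Let $Z(F)$ consist of the vertices outside $F$ that are neighbors of $F$ in $B$ or centers of dirty clusters. Then $|Z(F)|\le(6\ell^3+\ell^2)|F|\le7\ell^3|F|$.

We first assign portals to vertices. Let $a\notin F$ have level $i$, and suppose $C_{i,j}(a)$ is dirty for some $j$. Let $\rho(a)\ge1$ be the least such $j$, and let $D(a):=C_{i,\rho(a)-1}(a)$. This cluster is clean. It contains $a$, so its center has level $i$ and it has a backbone path. Follow that path from $z(D(a))$, and stop just before the first vertex of $F$, or at the end if there is none. Call the stopping vertex $\port(a)$. In both cases $\port(a)\in Z(F)$.

\begin{lemma}\label{lem:port}
For $a$ and $i$ as above and any $w\in D(a)$, the set $\bigcup_{j'<\rho(a)}\up(C_{i,j'}(w))$ contains a path from $w$ to $\port(a)$ that avoids $F$.
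\end{lemma}
\begin{proof}
The inner paths for $j'<\rho(a)-1$ lead from $w$ to $z(D(a))$ within the clean cluster $D(a)$. The backbone path of $D(a)=C_{i,\rho(a)-1}(w)$ continues to $\port(a)$.
\end{proof}

The next lemma is the heart of the construction. The idea is to cut a path at its minimal dirty subpaths. The stretch between two consecutive ones lies in a clean cluster, and we lift it to that cluster's tree.

\begin{lemma}\label{lem:lift}
The portals $Z(F)$ satisfy the connectivity preservation property of Definition~\ref{def:emb}.
\end{lemma}
\begin{proof}
Let $Q=(v_0,\ldots,v_L)$ be a path in $G-F$. Call a subpath $I$ dirty if $C(I)$ is dirty, and clean otherwise. Single vertices of $Q$ are clean, and subpaths of clean subpaths are clean.

Let $I_1,\ldots,I_q$ be the minimal dirty subpaths, where $I_s$ runs from index $f_s$ to index $g_s>f_s$. None contains another, so we can order them with both $f_s$ and $g_s$ strictly increasing. In each $I_s$ fix a vertex $a_s$ of largest level. Since $C(I_s)$ is dirty, $\rho(a_s)$ is defined and
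\begin{equation}\label{eq:rho}
\rho(a_s)\le\scl(I_s).
\end{equation}
Set $w_0:=v_0$, $w_{q+1}:=v_L$, and $w_s:=\port(a_s)$ for $1\le s\le q$.

Put $f_0:=-1$ and $g_{q+1}:=L+1$. Fix $0\le s\le q$, and let $W$ be the subpath from index $f_s+1$ to index $g_{s+1}-1$. It is nonempty. It contains none of the minimal dirty subpaths, so it is clean. Let $i:=\lev(W)$, $j:=\scl(W)$ and $J:=C(W)$. We find a node of the tree $J$ that is supported by $Q$ and reaches $w_s$. The node for $w_{s+1}$ is found in the same tree by the mirror-image argument at the other end of $W$.

\emph{The branch to the first vertex.} Let $u$ be the first vertex of $W$. The branch of its copy $\{u\}$ consists of the clusters $C_{i,j'}(u)$ with $j'<j$. For each such $j'$, the path $W$ has an edge of scale greater than $j'$. The part of $W$ before the first such edge stays in $C_{i,j'}(u)$, so that edge is in the support of this cluster. Hence $Q$ supports $\{u\}$. The images on the branch include the inner paths of its clusters, and these join $u$ to $z(J)$ within the clean cluster $J$. Hence $\{u\}$ reaches $u$ in $G-F$. If $s=0$, then $u=w_0$ and we are done.

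\emph{From the first vertex to the portal.} Let $s\ge1$. The first edge of $I_s$ is $e=vu$, where $v:=v_{f_s}$. The subpath $I':=I_s-v$ is contained in $W$. We use the leaf $(u,e)$, which $Q$ supports. It remains to show that the images on its branch join $u$ to $\port(a)$ while avoiding $F$, where $a:=a_s$. Write $i':=\lev(a)=\lev(I_s)$ and $\rho:=\rho(a)$. By \eqref{eq:rho},
\begin{equation}\label{eq:max}
\rho\le\max\{\scl(e),\scl(I')\}.
\end{equation}

\emph{Case 1: $a\ne v$.} Then $a$ lies on $I'$, so $C(I')=C_{i',\scl(I')}(a)$. This cluster is clean, so $\rho>\scl(I')$ and $u\in C(I')\subseteq D(a)$. Now \eqref{eq:max} gives $\rho\le\scl(e)$. Thus $\img(u,e)$ contains $\up(C_{i',j'}(u))$ for all $j'<\rho$, and Lemma~\ref{lem:port} applies with $w=u$.

\emph{Case 2: $a=v$.} The image of the leaf contains $e$. By Lemma~\ref{lem:port} with $w=v$, it suffices to find $\up(C_{i',j'}(v))$ on the branch for every $j'<\rho$. For $j'<\scl(e)$ this set is in $\img(u,e)$.

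Suppose then that $\scl(e)\le j'<\rho$. By \eqref{eq:max} we have $\rho\le\scl(I')\le j$. Since $\lev(e)=i'$, the vertices $u$ and $v$ share their level-$i'$ cluster at every scale from $\scl(e)$ on. In particular $C_{i',\rho}(u)$ is dirty. If $i'\le i$, then \eqref{eq:nest} would put this cluster inside the clean cluster $J$. So $i'>i$. As $j'<j$, the node $C_{i,j'}(u)$ is on the branch, and its image contains $\up(C_{i',j'}(u))=\up(C_{i',j'}(v))$.
\end{proof}

Lemmas~\ref{lem:load} and~\ref{lem:lift} complete the proof of Theorem~\ref{thm:emb}.

\section{Online Rounding on Copy Trees}\label{sec:round}

In this section we round a growing fractional solution so that it withstands all failure sets simultaneously.

\subsection{Problem}

At each time $t=1,\ldots,\tau$, where $\tau\le n$, we receive disjoint sets $S_t,T_t\subseteq V$ and a vector $x^t\in\mathbb{R}_{\ge0}^E$ with $x^t\ge x^{t-1}$. The sequence does not depend on our random choices. Call $F\subseteq V$ \emph{tolerable} at time $t$ if $G-F$, with edge capacities $x^t$, has a flow of value $|F|+1$ from $S_t\setminus F$ to $T_t\setminus F$.

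\begin{theorem}\label{thm:round}
A randomized poly-time online algorithm maintains subgraphs $H^1\subseteq\cdots\subseteq H^\tau$ with $\E|H^\tau|\le O(\ell^{14})|x^\tau|+1$. With probability at least $1-1/n$, for every $t$ and every $F$ tolerable at time $t$, the graph $H^t-F$ contains an $S_t$--$T_t$ path. If all $x^t$ are equal, then $\ell^{14}$ can be replaced by $\ell^{12}$.
\end{theorem}

\subsection{Algorithm}

Sample the forest of Theorem~\ref{thm:emb}. Let $\delta:=2^{-c\ell}$ for a sufficiently large integer constant $c$. For each non-root node $\nu$, let $y^t_\nu$ be the smallest power of two in $[\delta,1]$ that is at least $\min\{1,x^t(\supp(\nu))/n\}$.

For each tree $J$ and each power of two $g\in[\delta,1]$, create $160\ell^3n$ independent \emph{trials}. Each is \emph{live} with probability $g$. A live trial has $\ell+1$ independent \emph{samples}. A sample draws an independent uniform threshold $\theta_\nu\in[0,1]$ for each non-root node $\nu$ of $J$. All of these choices are made once, at the start.

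At time $t$, a trial with parameter $g$ sets $p_J:=1$ for the root and
\[
p_\nu:=\min\{p_{\mathrm{parent}(\nu)},\ y^t_\nu/g\}
\]
for the other nodes. A sample \emph{selects} $\lambda$ if $\theta_\nu\le p_\nu/p_{\mathrm{parent}(\nu)}$ for all $\nu\in\br(\lambda)$. This happens with probability $p_\lambda$, and then the whole branch is selected. The subgraph $H^t$ is the union of the images of all non-root nodes selected so far.

\subsection{Analysis}

We begin with the guarantee for a single sample. This is the rounding of \cite{GKR00}, and we include the short proof.

\begin{lemma}\label{lem:gkr}
Fix a time and a sample. Let $\eta$ be a probability distribution on the nodes of $J$ that gives the subtree of each node $\nu$ mass at most $p_\nu$. With probability at least $1/(\ell+1)$, the sample selects a node $\lambda$ with $\eta(\lambda)>0$.
\end{lemma}
\begin{proof}
Let $\xi$ be the sum of $\eta(\lambda)/p_\lambda$ over selected nodes, so that $\E\xi=1$. Nodes $\lambda,\lambda'$ with lowest common ancestor $\nu$ are both selected with probability $p_\lambda p_{\lambda'}/p_\nu$. Therefore
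\[
\E\xi^2\le\sum_\lambda\eta(\lambda)\sum_{\nu\in\br(\lambda)\cup\{J\}}\frac{\eta(\text{subtree of }\nu)}{p_\nu}\le\ell+1.
\]
Finally, $\Pr[\xi>0]\ge(\E\xi)^2/\E\xi^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:round}]
\emph{Size.} Condition on the forest. Given the thresholds, whether a sample selects $\nu$ depends only on the values $y^t$ on $\br(\nu)$. There are at most $\ell$ of these, and each increases at most $c\ell$ times. So they take $O(\ell^2)$ joint values, and a sample ever selects $\nu$ with probability $O(\ell^2)\,y^\tau_\nu/g$. A trial is live with probability $g$. Summing over the $O(\ell)$ values of $g$, the $O(\ell^3n)$ trials and the $\ell+1$ samples bounds the expected size of $H^\tau$ by
\[
O(\ell^7n)\sum_\nu|\img(\nu)|\,y^\tau_\nu
\ \le\ O(\ell^7)\sum_e\load(e)\,x^\tau_e+O(\ell^7n)\,\delta\sum_\nu|\img(\nu)|.
\]
The last term is at most $1$ when $c$ is large enough. The first has expectation $O(\ell^{14})|x^\tau|$ by cost preservation. If all $x^t$ are equal, then the values $y^t$ never change and we save the factor $O(\ell^2)$.

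\emph{Connectivity.} Again condition on the forest. Fix a time $t$, a tolerable set $F$ of size $f$, and a subset $A\subseteq Z(F)$. Say that $(t,F,A)$ is \emph{crossed} if $H^t-F$ has a path from $S_t\cup A$ to $T_t\cup(Z(F)\setminus A)$. We bound the probability that it is not.

Under the capacities $x^t/n$, the graph $G-F$ has an $S_t$--$T_t$ flow of value $\phi:=(f+1)/n\le1$. Decompose it into paths $Q$ with weights $\phi_Q$. For each $Q$, Definition~\ref{def:emb} gives a sequence that starts in $S_t$, continues through portals and ends in $T_t$. So some consecutive pair has $w_s\in S_t\cup A$ and $w_{s+1}\in T_t\cup(Z(F)\setminus A)$. Assign $Q$ to the tree for this pair, and let $\lambda_Q$ and $\lambda'_Q$ be the nodes that reach $w_s$ and $w_{s+1}$.

Let $\phi_J$ be the weight assigned to the tree $J$. The trees with $\phi_J<\delta$ receive at most $\ell^2n\delta\le\phi/2$ in total. For any other tree, let $g$ be the largest power of two that is at most $\phi_J$. Let $\eta$ be the distribution of $\lambda_Q$ when a path assigned to $J$ is drawn with probability $\phi_Q/\phi_J$.

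If $\nu\in\br(\lambda_Q)$, then $Q$ uses an edge of $\supp(\nu)$. The total weight of such paths is thus at most $\min\{1,x^t(\supp(\nu))/n\}\le y^t_\nu$. So $\eta$ gives the subtree of $\nu$ mass at most $y^t_\nu/g$. This mass is also at most that of the parent's subtree, so by induction it is at most $p_\nu$. The same holds for the nodes $\lambda'_Q$.

By Lemma~\ref{lem:gkr}, a live trial for $(J,g)$ selects none of the $\lambda_Q$ with probability at most $1/e$, and likewise for the $\lambda'_Q$. With probability at least $1-2/e>1/4$ it selects one node of each kind. Their branches join $z(J)$ to both sides in $H^t-F$, and then $(t,F,A)$ is crossed. Each trial for $(J,g)$ therefore succeeds with probability at least $g/4\ge\phi_J/8$. Trials are independent, so
\[
\Pr[(t,F,A)\text{ is not crossed}]\le\exp\left(-160\ell^3n\cdot\frac{\phi}{16}\right)=e^{-10\ell^3(f+1)}.
\]
There are at most $n^{f+1}2^{7\ell^3f}\le2^{8\ell^3(f+1)}$ triples with $|F|=f$. Summing over $f\ge0$ shows that all triples with tolerable $F$ are crossed with probability at least $1-1/n$.

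Suppose this happens and $F$ is tolerable at time $t$. Let $A$ be the set of portals that can be reached from $S_t$ in $H^t-F$. The path that crosses $(t,F,A)$ starts at a vertex reachable from $S_t$. It cannot end in $Z(F)\setminus A$, so it ends in $T_t$.
\end{proof}

\section{Survivable Network Design}\label{sec:sndp}

We now return to graphs with edge costs $c_e\ge0$ and requests $(S,T,r,b)$. We assume that the whole graph meets every request, so $r$ is at most the number $m$ of edges. Both applications follow from one tradeoff.

\begin{theorem}\label{thm:tradeoff}
For every $\mu>0$ there is a randomized poly-time online algorithm that always provides
\[
r':=\left\lfloor\frac{\mu(r+1)}{\mu+1}\right\rfloor
\]
of the $r$ paths of each request, at expected cost $O(\mu\log^{15}n)\cdot\OPT$. Offline, the factor is $O(\mu\log^{12}n)$.
\end{theorem}

\begin{proof}
If $\mu<1/m$, then $r'=0$ for every request, so assume $\mu\ge1/m$. We buy all zero-cost edges at the start. We then work in phases, each with a guess $\Lambda$ for $\OPT$. The first phase begins when the zero-cost edges first fail to meet a request in full, and its guess is the smallest positive edge cost.

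\emph{Removing the costs.} Form $G_\Lambda$ by discarding the edges that cost more than $\Lambda$ and replacing every other edge $e$ by a path of $2+\lfloor mc_e/\Lambda\rfloor$ unweighted edges. The new vertices have capacity $1$ in every request. This graph is simple and has at most $N:=2n^2$ vertices and at most $N$ edges. We apply the previous sections with $N$ in place of $n$, so $\ell=O(\log n)$.

If $\OPT\le\Lambda$, then some subgraph $O$ of $G_\Lambda$ with at most $3m$ edges meets all requests. Conversely, given $H\subseteq G_\Lambda$, we buy each original edge whose path lies entirely in $H$. This costs at most $|H|\Lambda/m$ and preserves all paths between original vertices.

\emph{The fractional solution.} A phase starts with $x_e=1/N$ on all edges of $G_\Lambda$ and processes all requests from the beginning. For a request $(S,T,r,b)$, compute a maximum $S$--$T$ flow with edge capacities $x$ and vertex capacities $b$. If its value is less than $r$, a minimum cut consists of vertices $F$ and edges $K$ with $b(F)+x(K)<r$. Double $x_e$ for all $e\in K$ and repeat.

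An edge has $x_e<r\le N$ whenever it is doubled, so it is doubled at most $2\ell$ times. Suppose $O$ exists. At most $b(F)$ of its $r$ edge-disjoint paths meet $F$, so $K$ contains at least $r-b(F)$ edges of $O$. This exceeds the increase $x(K)$ in $|x|$. Hence $K$ is never empty, and $|x|\le1+2\ell|O|\le7\ell m$.

If $K$ is ever empty or $|x|$ exceeds $7\ell m$, then $\OPT>\Lambda$. In that case we double $\Lambda$ and start a new phase, keeping all purchases. The last guess is therefore at most $2\OPT$. Each phase makes polynomially many doubling steps, and the number of phases is polynomial in the input length.

\emph{Rounding.} Once the flow for a request has value at least $r$, we pass $S$, $T$ and $\mu x$ to the algorithm of Theorem~\ref{thm:round}. Each phase uses a fresh copy of that algorithm. The phases and the vectors $x$ depend only on the requests, as the theorem requires.

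Consider any vertex set $F$ of $G_\Lambda$ with $b(F)<r'$. The definition of $r'$ gives $(b(F)+1)(\mu+1)\le\mu(r+1)$, and so
\[
|F|+1\le b(F)+1\le\mu\,(r-b(F)).
\]
Deleting $F$ destroys at most $b(F)$ units of the flow. Thus $F$ is tolerable for $\mu x$.

With probability at least $1-1/N$, therefore, no request of the phase has such a set $F$ separating $S$ from $T$ in the rounded subgraph. By Menger's theorem the subgraph then has $r'$ paths from $S$ to $T$ that respect the vertex capacities. They are edge-disjoint because every edge of $G_\Lambda$ has an endpoint of capacity $1$.

We check for these paths with a flow computation. If they are missing, we buy all of $G_\Lambda$. It has $r\ge r'$ such paths, since it carries a flow of value $r$ and the vertex capacities are integral. This step adds at most one edge per phase in expectation.

A phase thus has expected cost at most $(O(\ell^{14})\cdot7\ell m\mu+2)\Lambda/m=O(\mu\ell^{15})\Lambda$. The guesses sum to at most $4\OPT$, which proves the online bound.

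\emph{Offline.} For a guess $\Lambda$, minimize $|x|$ subject to the existence of the above flow for every request. This is a linear program of polynomial size, and its value is at most $3m$ if $\OPT\le\Lambda$. Double $\Lambda$ until the value is at most $3m$. Then round the single vector $\mu x$ as above, using the last sentence of Theorem~\ref{thm:round}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\mu=1/\epsilon$ and let $r_0:=\lceil(1-\epsilon)r\rceil\le r$. Then $(1+\epsilon)r_0\le r_0+\epsilon r<r+1$. Hence $r'=\lfloor(r+1)/(1+\epsilon)\rfloor\ge r_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:thin}]
Request $\kappa_G(u,v)$ internally disjoint paths for every connected pair $u,v$. There are at most $n^2$ requests, which changes $\log n$ by a constant factor, and $\OPT$ is at most the total cost. Apply the offline part of Theorem~\ref{thm:tradeoff} with $\mu=1/\Theta(\gamma\log^{12}n)\le1$. Then $r'\ge\lfloor\mu r/2\rfloor$, and some outcome costs no more than the expectation.
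\end{proof}

\section{Conclusion and Future Work}

We showed that the polynomial cost of vertex-connectivity network design comes entirely from the last small fraction of each requirement. The rest can be bought online at poly-log times the optimal cost. The proof uses copies of vertices to prepare a single forest for every possible failure set.

Two questions seem natural. First, our exponents are far from any known lower bound. Ten of the logarithms come from the load and the portal number of the embedding, so that is the place to look for savings. Second, our algorithm is randomized and assumes that the requests are fixed in advance. A deterministic version would need a worst-case bound on the load, perhaps by the methods of \cite{HHZ}. It would also need a deterministic replacement for the online group Steiner rounding on trees.

\begin{thebibliography}{99}
\small
\bibitem{AAABN} N. Alon, B. Awerbuch, Y. Azar, N. Buchbinder and J. Naor. A general approach to online network optimization problems. \emph{ACM Trans. Algorithms}, 2006.
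\bibitem{AP} B. Awerbuch and D. Peleg. Sparse partitions. \emph{FOCS}, 1990.
\bibitem{Bartal} Y. Bartal. Probabilistic approximation of metric spaces and its algorithmic applications. \emph{FOCS}, 1996.
\bibitem{BM} Y. Bartal and M. Mendel. Multiembedding of metric spaces. \emph{SIAM J. Comput.}, 2004.
\bibitem{CCK} T. Chakraborty, J. Chuzhoy and S. Khanna. Network design for vertex connectivity. \emph{STOC}, 2008.
\bibitem{CGL} P. Chalermsook, F. Grandoni and B. Laekhanukit. On survivable set connectivity. \emph{SODA}, 2015.
\bibitem{CEGS} C. Chekuri, G. Even, A. Gupta and D. Segev. Set connectivity problems in undirected graphs and the directed Steiner network problem. \emph{ACM Trans. Algorithms}, 2011.
\bibitem{CLLZ} Q. Chen, B. Laekhanukit, C. Liao and Y. Zhang. Survivable network design revisited: Group-connectivity. \emph{FOCS}, 2022.
\bibitem{CK} J. Chuzhoy and S. Khanna. An $O(k^3\log n)$-approximation algorithm for vertex-connectivity survivable network design. \emph{FOCS}, 2009.
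\bibitem{DEHLS} S. Dehghani, S. Ehsani, M. Hajiaghayi, V. Liaghat and S. Seddighin. Greedy algorithms for online survivable network design. \emph{ICALP}, 2018.
\bibitem{DP} R. Duan and S. Pettie. Connectivity oracles for graphs subject to vertex failures. \emph{SIAM J. Comput.}, 2020.
\bibitem{FL} A. Filtser and H. Le. Clan embeddings into trees, and low treewidth graphs. \emph{STOC}, 2021.
\bibitem{GHL} M. Garg, F. Hommelsheim and A. Lindermayr. Optimal online weighted connectivity augmentation. arXiv:2610.42046, 2026.
\bibitem{GKR00} N. Garg, G. Konjevod and R. Ravi. A polylogarithmic approximation algorithm for the group Steiner tree problem. \emph{J. Algorithms}, 2000.
\bibitem{GKR12} A. Gupta, R. Krishnaswamy and R. Ravi. Online and stochastic survivable network design. \emph{SIAM J. Comput.}, 2012.
\bibitem{HHZ} B. Haeupler, D. E. Hershkowitz and G. Zuzic. Deterministic tree embeddings with copies for algorithms against adaptive adversaries. arXiv:2102.05168, 2021.
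\bibitem{HS} M. Hajiaghayi and S. Seddighin. Online survivable network design with arbitrarily small connectivity loss. arXiv:2611.16521, 2026.
\bibitem{Jain} K. Jain. A factor 2 approximation algorithm for the generalized Steiner network problem. \emph{Combinatorica}, 2001.
\bibitem{KKL} G. Kortsarz, R. Krauthgamer and J. R. Lee. Hardness of approximation for vertex-connectivity network design problems. \emph{SIAM J. Comput.}, 2004.
\bibitem{Long} Y. Long. Vertex-failure distance oracles and labeling schemes: Compact and constant-approximate. arXiv:2610.02016, 2026.
\bibitem{LMT} Y. Long, S. Mahabadi and J. Tarnawski. Online vertex connectivity augmentation. arXiv:2611.15669, 2026.
\bibitem{MPX} G. L. Miller, R. Peng and S. C. Xu. Parallel graph decompositions using random shifts. \emph{SPAA}, 2013.
\bibitem{NPS} J. Naor, D. Panigrahi and M. Singh. Online node-weighted Steiner tree and related problems. \emph{FOCS}, 2011.
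\bibitem{Nutov} Z. Nutov. Approximating minimum-cost connectivity problems via uncrossable bifamilies. \emph{ACM Trans. Algorithms}, 2012.
\end{thebibliography}

\end{document}
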